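# Relating Skein Modules and Habiro Rings of Number Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed oriented 3-manifold and $\chi$ a rigid irreducible $\mathrm{SL}_2(\mathbb C)$-character with trace field $K$, for instance a hyperbolic holonomy. We complete the integral Kauffman bracket skein module of $M$ at all roots of unity of odd order, after inverting finitely many primes. We show that the part lying over $\chi$ is an invertible module over the Habiro ring of $K$, introduced by Garoufalidis, Scholze, Wheeler and Zagier. The Frobenius twist in the definition of this ring comes from Chebyshev threading. Every framed link in $M$ thus has a topological invariant which unifies an integral perturbative series at $\chi$ with values at roots of unity. The proofs use skein theory and commutative algebra.

## 1 Introduction

This paper connects two objects attached to a closed connected oriented 3-manifold $M$. One is its Kauffman bracket skein module over $\mathbb Z[A^{\pm1}]$, defined by links and two local relations. The other is the Habiro ring of the trace field of a flat connection, defined by gluing power series along Frobenius automorphisms.

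### Skein modules

For generic $A$, skein theory is governed by semisimple representation theory. In this setting Haïoun [Hai] identifies stated skein algebras with internal skein algebras, and Gunningham, Jordan and Safronov [GJS] use the latter to prove that the skein module of $M$ is finite-dimensional. The paper [Hai] ends by asking what becomes of this theory over the integers and at roots of unity. We take up that question for closed 3-manifolds. Our tool is the skein category, whose excision property holds over any ring.

We write $A=-q$. At $q=1$ the skein module is a commutative ring $C(M)$, and $C(M)\otimes\mathbb C$ is the coordinate ring of the $\mathrm{SL}_2$-character scheme [Bu, PS]. A representation $\rho$ gives the homomorphism $\chi\colon C(M)\to\mathbb C$ with $\chi(\gamma)=-\operatorname{tr}\rho(\gamma)$.

We call $\chi$ *rigid* if it is an isolated reduced point of this scheme. Its values then generate a number field $K$. By Weil rigidity, any lift of the holonomy of a closed hyperbolic manifold is rigid, and it is also irreducible.

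### Roots of unity

Suppose $q$ is a complex root of unity of odd order $N$. Bonahon and Wong [BW] showed that $C(M)$ acts on the skein module by threading the $N$-th Chebyshev polynomial along knots. The fibre at an irreducible character is one-dimensional [FKL]; see also [FFK] and, for a non-semisimple version, [Ki]. These results treat one root of unity at a time, in characteristic zero. They do not relate the lines obtained for different $N$.

### Habiro rings

Habiro [Hab] unified the Witten–Reshetikhin–Turaev invariants of an integral homology sphere into one element of a completion of $\mathbb Z[q]$. Garoufalidis and Lê [GL] extended this to a map defined on the skein module. Both constructions concern the trivial connection.

For other connections, Garoufalidis, Scholze, Wheeler and Zagier [GSWZ] introduced a ring $\mathcal H_R$ for $R=\mathcal O_K[1/\Delta]$. An element consists of a power series at each root of unity. The series at orders $N$ and $pN$ must agree $p$-adically, up to the Frobenius automorphism of $R$ at $p$. They also define $\mathcal H_R$-modules indexed by $K_3(K)$, and produce elements by formal Gaussian integration from Nahm data, such as those coming from ideal triangulations. Garoufalidis and Wheeler [GW] treat the abelian connections on a knot complement.

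Throughout, $\mathcal H_R$ denotes the part of the Habiro ring that involves roots of unity of odd order.

### Relating skein modules and Habiro rings

We show that the Habiro ring of $K$ is already present in the skein module. Let $\Phi_N$ be the $N$-th cyclotomic polynomial and $R_N$ the $\Phi_N$-adic completion of $R[q]$.

**Theorem 1.1** (Theorems 3.4 and 5.2). *Let $\chi$ be a rigid irreducible character of $M$, with trace field $K$. There is an integer $\Delta\geq1$ such that the following holds for $R=\mathcal O_K[1/\Delta]$.*

1. *For each odd $N$, the $\Phi_N$-adic completion of $\mathrm{Sk}(M)[1/\Delta]$ has a split quotient $\mathcal L_N$ that is an invertible $R_N$-module. Modulo $\Phi_N$ it is the part lying over $\chi$, and $R$ acts on it by threading.*
2. *For $p\nmid\Delta$, the $p$-adic completions of $\mathcal L_N$ and $\mathcal L_{pN}$ coincide, and the two actions of $R$ differ by the Frobenius at $p$.*
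3. *The compatible families form an invertible $\mathcal H_R$-module $\mathcal L(M,\chi)$. The natural map*
$$\mathrm{Sk}(M)[1/\Delta]\to\mathcal L(M,\chi),\qquad L\mapsto\langle L\rangle,$$
*has dense image.*

*All of this depends only on $M$, $\chi$ and $\Delta$.*

The proof has three steps.

- We lift the action of $R$ from a root of unity to all its infinitesimal neighbourhoods. Threaded knots are no longer central there, but $R$ lifts to the centre of a quotient of the skein category of a Heegaard surface.
- We show that the fibres have dimension at most one for all odd $N$ and in all characteristics $p\nmid\Delta$, with $\Delta$ independent of $N$. Reducing the complex results modulo $p$ would not give this uniformity. We obtain it from an argument with Dehn twists.
- The gluing converts non-vanishing at infinitely many complex roots of unity into the absence of torsion.

### Wilson loops

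The empty link generates $\mathcal L_1$, so we can normalise by it.

**Corollary 1.2** (Corollaries 5.3 and 5.4). *Every framed link $L\subset M$ has an invariant $W(L)\in R[[q-1]]$ that satisfies the Kauffman relations, with $W(\varnothing)=1$ and constant term $\chi(L)$.*

1. *If $p\nmid\Delta$ and $\zeta$ has order $p^b$, then $W(L)$ converges $p$-adically at $\zeta$. Up to Frobenius, its value is the algebraic number assigned to $L$ by the fibre of the skein module at $(\zeta,\chi)$.*
2. *If $\chi(L)$ does not lie in an abelian extension of $\mathbb Q$, then $W(L)$ is not a rational function of $q$.*

We do not identify $\mathcal L(M,\chi)$ with the module that [GSWZ] attaches to the Bloch class of $\chi$. This and the other limits of the result are stated in Remark 5.6.

## 2 Preliminaries

We recall skein categories and threading, and we set up the descent formalism for Habiro rings. The letter $N$ always denotes an odd positive integer, and $\mathbb Z[\zeta_N]=\mathbb Z[q]/\Phi_N$.

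### 2.1 Skein categories

Let $B$ be a commutative $\mathbb Z[q^{\pm1}]$-algebra and $Y$ an oriented 3-manifold. The module $\mathrm{Sk}(Y;B)$ is spanned by isotopy classes of framed links, modulo the Kauffman relations with $A=-q$. We omit $B$ when it is $\mathbb Z[q^{\pm1}]$. Relative skein modules are defined in the same way, using tangles with prescribed endpoints.

For an oriented surface $\Sigma$, the skein category $\mathcal A$ has finite sets of framed points as objects and relative skein modules of $\Sigma\times[0,1]$ as morphisms. The endomorphisms of the empty set form the skein algebra $\mathrm{Sk}(\Sigma;B)$, which is free on multicurves.

Fix a Heegaard splitting $M=H_1\cup_\Sigma H_2$ of genus $g\geq2$. The relative skein modules of $H_1$ and $H_2$ form a right $\mathcal A$-module $\mathcal M_1$ and a left $\mathcal A$-module $\mathcal M_2$.

**Theorem 2.1** (Excision [Wal, GJS]). *Gluing tangles gives an isomorphism $\mathcal M_1\otimes_{\mathcal A}\mathcal M_2\simeq\mathrm{Sk}(M;B)$.*

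The proof is by general position and works for any $B$.

The ring $C(Y)=\mathrm{Sk}(Y)/(q-1)$ has generators $[\gamma]$, $\gamma\in\pi_1Y$, and relations
$$[1]=-2,\qquad[\alpha\beta]=[\beta\alpha],\qquad[\alpha][\beta]=-[\alpha\beta]-[\alpha\beta^{-1}].$$
It is finitely generated for compact $Y$ [Bu, PS]. Let $I_i$ be the kernel of the surjection $C(\Sigma)\to C(H_i)$. The presentation and van Kampen's theorem give
$$C(M)=C(\Sigma)/(I_1+I_2).\tag{2.1}$$

### 2.2 Threading

Let $T_n$ be the polynomial with $T_n(u+u^{-1})=u^n+u^{-n}$. For a framed knot $\gamma$, we define $T_n(\gamma)$ by taking parallel copies.

**Theorem 2.2** ([BW, Le]). *The following hold for absolute and relative skein modules of $Y$ over $B$.*

1. *If $q^{2n}=1$ in $B$, then $T_n(\gamma)$ may be passed through any other strand. Adding $T_n(\gamma)$ to a skein therefore defines an endomorphism $\theta_n(\gamma)$, and these endomorphisms commute.*
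2. *If $\Phi_N(q)=0$ in $B$, then $\gamma\mapsto\theta_N(\gamma)$ extends to an action of $C(Y)$.*

Both statements are usually given over $\mathbb C$, so we explain why they hold over $B$.

For the first, consider an annulus with one through strand. Multiplying by the core on the two sides gives $Au+A^{-1}u^{-1}$ and $A^{-1}u+Au^{-1}$, where $u$ is the twist. Their images under $T_n$ agree whenever $A^{2n}=1$.

The identities needed for the second take place in thickened surfaces, whose skein modules are free. They therefore descend from $\mathbb C$ to $\mathbb Z[\zeta_N]$, and then extend to $B$.

For a polynomial $f$ in framed knots, $\theta_n(f)$ denotes the same polynomial in the operators $\theta_n(\gamma)$. Since $T_{pn}\equiv T_n^p$ modulo a prime $p$, we have
$$\theta_{pn}(\gamma)\equiv\theta_n(\gamma)^p\pmod p.\tag{2.2}$$

**Theorem 2.3** ([FKL] for irreducible characters, [DKS, Theorem 2.2] in general). *Let $q\in\mathbb C$ have odd order and let $\chi$ be any character of $M$. Then $\mathrm{Sk}(M;\mathbb C)$ has a nonzero quotient on which $C(M)$ acts through $\chi$.*

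**Proposition 2.4.** *Let $H$ be a handlebody of genus $g\geq2$.*

1. *$\mathrm{Sk}(H;\mathbb Z[\zeta_N])$ is finitely generated over $C(H)\otimes\mathbb Z[\zeta_N]$.*
2. *Let $k$ be an algebraically closed field in which $q$ has order $N$. Then $\mathrm{Sk}(H;k)$ is free of rank $N^{3g-3}$ at every regular point of $\operatorname{Spec}(C(H)\otimes k)$.*

*Proof.* Write $H=F\times[0,1]$ with $F$ planar, and choose an ideal triangulation of $F$. It has $3g-3$ edges. Normal coordinates identify multicurves with a monoid $\Gamma$, which is the intersection of a pointed rational cone with a lattice of rank $3g-3$.

Filter the skein algebra by the sum of the normal coordinates. The product of two multicurves $x,y\in\Gamma$ is a power of $A$ times $x+y$, plus lower terms [AF]. Threading $x$ with $T_N$ gives $Nx$ plus lower terms. Since $\Gamma$ is a finite union of translates of $N\Gamma$, the first statement follows.

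For the second, put $C=C(H)\otimes k$ and $S=\mathrm{Sk}(H;k)$, and view $C$ as a central subalgebra of $S$. Then $\operatorname{gr}C$ is a commutative twisted monoid algebra on $N\Gamma$, hence isomorphic to $k[N\Gamma]$.

Split $\operatorname{gr}S$ according to the cosets of the lattice spanned by $N\Gamma$. After inverting the monomials of $k[N\Gamma]$, each summand is free of rank one. Rescaling its basis therefore identifies it with the corresponding summand of $k[\Gamma]$. Thus $\operatorname{gr}S\simeq k[\Gamma]$ as a $k[N\Gamma]$-module.

By Hochster's theorem [Ho], normal affine monoid algebras are Cohen–Macaulay. So $\operatorname{gr}C$ and $\operatorname{gr}S$ are free over the polynomial ring on a homogeneous system of parameters of $\operatorname{gr}C$, with ranks in the ratio $1:N^{3g-3}$. Lifting the parameters gives the same statement for $C$ and $S$. Hence $S$ is a maximal Cohen–Macaulay module of rank $N^{3g-3}$ over the domain $C$. Such a module is free at regular points. ∎

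### 2.3 Habiro rings

Let $K$ be a number field, $\Delta$ a positive even multiple of its discriminant, and $R=\mathcal O_K[1/\Delta]$. Recall that $R_N$ is the $\Phi_N$-adic completion of $R[q]$. It is a regular ring of dimension two.

For $p\nmid\Delta$, let $R_{N,p}$ be the $(p,\Phi_N)$-adic completion of $R[q]$. The ideals $(p,\Phi_N)$ and $(p,\Phi_{pN})$ have the same radical, so $R_{pN,p}=R_{N,p}$. Let $\varphi_p$ be the automorphism of this ring that fixes $q$ and acts on the $p$-adic completion of $R$ by the Frobenius lift.

**Definition 2.5.** The Habiro ring is
$$\mathcal H_R=\Big\{(f_N)\in\prod_{N\text{ odd}}R_N\ :\ f_N=\varphi_p(f_{pN})\text{ in }R_{N,p}\text{ for all }N\text{ and all }p\nmid\Delta\Big\}.$$

A *Habiro line* $\mathcal L$ is a family of invertible $R_N$-modules $\mathcal L_N$, together with $\varphi_p$-semilinear bijections $\mathcal L_{pN,p}\to\mathcal L_{N,p}$ for $p\nmid\Delta$. Here $\mathcal L_{N,p}=\mathcal L_N\otimes R_{N,p}$. We write $\Gamma(\mathcal L)$ for the $\mathcal H_R$-module of compatible families.

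This is the gluing condition of [GSWZ], restricted to odd orders and written with $\Phi_N$-adic completions in place of Taylor series; compare [Wag].

Let $P=\prod\Phi_N^{v_N}$ be a finite product. For $p\nmid\Delta N$, the gluing maps give a homomorphism
$$\mathcal L_{N,p}/P\longrightarrow\prod_{b\geq0}\mathcal L_{Np^b,p}\big/\Phi_{Np^b}^{\,v_{Np^b}}.$$
It is injective with finite cokernel, and it is bijective for all but finitely many pairs $(N,p)$.

Let $\mathcal L[P]\subset\prod_N\mathcal L_N/\Phi_N^{v_N}$ be the set of tuples that lie $p$-adically in the images of all these maps. It is a finitely generated $\mathbb Z[1/\Delta]$-module, with $p$-adic completion
$$\mathcal L[P]\otimes\mathbb Z_p=\prod_{N\text{ prime to }p}\mathcal L_{N,p}/P.\tag{2.3}$$

We have $\Gamma(\mathcal L)=\varprojlim_P\mathcal L[P]$. Indeed, a compatible family lies in every $\mathcal L[P]$. Conversely, for a family in the limit, the components at $N$ and $pN$ agree modulo $(\Phi_N^j,\Phi_{pN}^j)$ for every $j$, so they agree. We give $\Gamma(\mathcal L)$ the limit topology.

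**Proposition 2.6.** *For a Habiro line $\mathcal L$, the module $\Gamma(\mathcal L)$ is invertible over $\mathcal H_R$, and $\Gamma(\mathcal L)\otimes R_N\simeq\mathcal L_N$.*

*Proof.* The trivial line gives Noetherian rings $\mathcal H[P]$ of dimension at most one. By (2.3), $\mathcal L[P]$ is invertible over $\mathcal H[P]$, with inverse $\mathcal L^\vee[P]$. Moreover $\mathcal L[P]=\mathcal L[P']/P$ whenever $P$ divides $P'$.

Along a cofinal chain starting at $P=1$, we construct compatible elements $s_1,s_2\in\mathcal L[P]$ and $t_1,t_2\in\mathcal L^\vee[P]$ with $s_1t_1+s_2t_2=1$. Suppose they are given for $P$, and let $P'$ be the next term.

By prime avoidance, lift $s_1$ so that it is nonzero at each minimal prime of $\mathcal H[P']$ not containing $P$. Outside $V(P)$ it then vanishes at finitely many closed points. By the Chinese remainder theorem, lift $s_2$ so that it is nonzero at these points. Now $s_1,s_2$ generate $\mathcal L[P']$, so $\sum s_it_i'=1$ for some $t_i'$. Arbitrary lifts of the $t_i$ satisfy $\sum s_it_i=1+Pz$ for some $z$. Replace $t_i$ by $t_i-Pzt_i'$.

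In the limit, $s_1t_1+s_2t_2=1$ in $\mathcal H_R$. So $\Gamma(\mathcal L)$ is the image of the idempotent matrix $(s_it_j)$, which has trace $1$ and determinant $0$. Over $R_N$ the image of the same matrix is $\mathcal L_N$. ∎

## 3 The action

In this section $\chi$ is any rigid character of $M$, possibly reducible. We construct the modules $\mathcal L_N$ and their gluing.

The field $K$ is a direct factor of $C(M)\otimes\mathbb Q$. Since $C(M)$ is finitely generated, we may choose an even multiple $\Delta$ of the discriminant of $K$ such that
$$C(M)[1/\Delta]=R\times C',\qquad R=\mathcal O_K[1/\Delta],\tag{3.1}$$
with $\chi$ the first projection. Put $R^+=R\times\mathbb Z[1/\Delta]$. This is a finite étale $\mathbb Z[1/\Delta]$-algebra, and it maps to $C(M)[1/\Delta]$. From now on $\Delta$ is inverted in all skein modules and skein categories.

Let $K'$ be the Galois closure of $K$, with Galois group $G$, and let $O'=\mathcal O_{K'}[1/\Delta]$. Then $R\otimes O'$ is a product of copies of $O'$. Its primitive idempotents $e_\iota$ are indexed by the embeddings $\iota\colon K\to K'$.

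We write $Z(\mathcal C)$ for the centre of a linear category, that is, the ring of natural endomorphisms of the identity functor.

**Lemma 3.1.** *Let $\mathcal C$ be a $\mathbb Z[1/\Delta]$-linear category and let $\Phi\in Z(\mathcal C)$ be nilpotent. Every ring homomorphism $R^+\to Z(\mathcal C/\Phi)$ lifts uniquely to $Z(\mathcal C)$.*

*Proof.* First consider a central idempotent of $\mathcal C/\Phi$. Lift it to an idempotent $e_x\in\operatorname{End}(x)$ for each object $x$. The module $(1-e_y)\operatorname{Hom}(x,y)e_x$ equals $\Phi$ times itself, so it is zero. The same holds for $e_y\operatorname{Hom}(x,y)(1-e_x)$. Hence the family $(e_x)$ is central.

Commuting idempotents that differ by a nilpotent are equal. So the lift is unique, and decompositions of $1$ into orthogonal central idempotents lift uniquely.

This proves the lemma after tensoring with $O'$, which splits $R^+$. By uniqueness, the lift $R^+\otimes O'\to Z(\mathcal C)\otimes O'$ is $G$-equivariant. It therefore descends along the étale Galois extension $\mathbb Z[1/\Delta]\subset O'$. ∎

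**Proposition 3.2.** *The threading action of $R^+$ on $\mathrm{Sk}(M)/\Phi_N$ lifts to $\mathbb Z[q]$-linear actions on the modules $\mathrm{Sk}(M)/\Phi_N^j$, compatibly in $j$.*

*Proof.* Write $\Phi=\Phi_N$. Theorem 2.2 gives a homomorphism $\theta_N\colon C(\Sigma)\to Z(\mathcal A/\Phi)$. Let $\mathcal J_i\subset\mathcal A$ be the preimage of the two-sided ideal generated by $\theta_N(I_i)$.

On $\mathcal M_i/\Phi$, threading factors through $C(H_i)$. Therefore
$$\mathcal M_1\mathcal J_1\subset\Phi\mathcal M_1,\qquad\mathcal J_2\mathcal M_2\subset\Phi\mathcal M_2.$$
Put $\mathcal A_j=\mathcal A/(\mathcal J_1^j+\mathcal J_2^j)$. Then $\Phi^j=0$ in $\mathcal A_j$. Together with these inclusions, Theorem 2.1 gives
$$\mathrm{Sk}(M)/\Phi^j=\mathcal M_1\otimes_{\mathcal A}\mathcal A_j\otimes_{\mathcal A}\mathcal M_2.$$
In particular $Z(\mathcal A_j)$ acts on $\mathrm{Sk}(M)/\Phi^j$.

The ring $C(\Sigma)[1/\Delta]/(I_1^j+I_2^j)$ maps to $Z(\mathcal A_j/\Phi)$. By (2.1) it is a nilpotent extension of $C(M)[1/\Delta]$, so the map from the étale algebra $R^+$ lifts to it uniquely. Lemma 3.1 now gives a homomorphism $R^+\to Z(\mathcal A_j)$. The uniqueness of both lifts gives compatibility in $j$. ∎

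We define $\mathcal L_N$ to be the image of the idempotent $(1,0)\in R^+$ on $\varprojlim_j\mathrm{Sk}(M)/\Phi_N^j$. It is a $\Phi_N$-adically complete $R_N$-module, and
$$\mathcal L_N/\Phi_N=\mathrm{Sk}(M;\mathbb Z[\zeta_N])\otimes_{C(M)}R.\tag{3.2}$$

Over a finite ring, the action can be described without the Heegaard splitting. Let $\pi_{N,\iota}$ be the projector by which $e_\iota$ acts, after extending scalars to $O'$.

**Lemma 3.3.** *Let $p\nmid\Delta$, and let $D$ be a finite quotient of $O'[q]$ in which $p$ and $\Phi_N$ are nilpotent. Let $f$ be any polynomial in framed knots, with coefficients in $O'$, that represents $e_\iota\in C(M)\otimes O'$. If $b$ is a sufficiently large multiple of $|G|$, then*
$$\pi_{N,\iota}=\theta_{Np^b}(f)^{p^c}\quad\text{on }\mathrm{Sk}(M;D)\text{ for all large }c.$$

*Proof.* The element $q^N-1$ is nilpotent in $D$, so $q^{Np^b}=1$ for large $b$. Hence $z=\theta_{Np^b}(f)$ is defined.

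Let $\mathfrak n=(p,\Phi_N)\subset D$. Every $x\in O'$ satisfies $x^{p^b}\equiv x$ modulo $p$. So (2.2) gives
$$z\equiv\theta_N(f)^{p^b}=\pi_{N,\iota}\pmod{\mathfrak n}.$$
Thus $z^2-z$ is nilpotent. As $p$ is also nilpotent, $z^{p^c}$ is an idempotent for large $c$, and it is congruent to $\pi_{N,\iota}$ modulo $\mathfrak n$.

The idempotents obtained from two choices of $f$ commute by Theorem 2.2. They agree modulo the nilpotent ideal $\mathfrak n$, so they are equal. We may therefore take $f$ to be a polynomial in simple closed curves on $\Sigma$. Then $z$ comes from $Z(\mathcal A\otimes D)$, so it commutes with $\pi_{N,\iota}$. The same argument gives $z^{p^c}=\pi_{N,\iota}$. ∎

**Theorem 3.4.** *Let $\chi$ be a rigid character and let $\Delta$ be as in (3.1).*

1. *The $R_N$-module $\mathcal L_N$ is finitely generated.*
2. *As a quotient of the completed skein module, and as an $R_N$-module, $\mathcal L_N$ does not depend on the Heegaard splitting.*
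3. *For $p\nmid\Delta$, the modules $\mathcal L_{N,p}$ and $\mathcal L_{pN,p}$ are the same quotient of the $(p,\Phi_N)$-adic completion of $\mathrm{Sk}(M)$. An element $r\in R$ acts on $\mathcal L_{pN,p}$ as $\varphi_p(r)$ acts on $\mathcal L_{N,p}$.*

*Proof.* (1) The module $\mathrm{Sk}(M)$ is a quotient of $\mathrm{Sk}(H_1)$. By (3.2) and Proposition 2.4, $\mathcal L_N/\Phi_N$ is finitely generated. Completeness gives the claim.

(2) The $\mathbb Z[1/\Delta]$-module $\mathcal L_N/\Phi_N^j$ is finitely generated. So an element of it vanishes as soon as it vanishes modulo $p^a$ for all $p\nmid\Delta$ and all $a$. Hence the kernel of the projection, and the action of $R$, are determined by their reductions modulo prime powers. After the faithfully flat extension to $O'$, these reductions are given by the projectors $\pi_{N,\iota}$. Lemma 3.3 describes these projectors in terms of $M$ alone.

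(3) It suffices to compare projectors over a local ring $D$ as in Lemma 3.3. This ring lies over a prime $\mathfrak p$ of $O'$. Let $\sigma\in G$ be the Frobenius element at $\mathfrak p$.

If $f$ represents $e_\iota$, then $\sigma f$ represents $e_{\sigma\iota}$. Take $n=Np^b$ with $b$ a large multiple of $|G|$. By (2.2) and the definition of $\sigma$,
$$\theta_{pn}(\sigma f)\equiv\theta_n(f)^p\pmod p.$$
By Lemma 3.3, large $p$-power powers of the two sides are $\pi_{pN,\sigma\iota}$ and $\pi_{N,\iota}$. These idempotents commute and agree modulo $p$, so
$$\pi_{pN,\sigma\iota}=\pi_{N,\iota}.$$

Summing over $\iota$ shows that the two quotients coincide. At level $pN$, an element $r$ acts by
$$\sum_\iota\sigma\iota(r)\,\pi_{N,\iota}=\sum_\iota\iota(\varphi_pr)\,\pi_{N,\iota}.$$
This is the action of $\varphi_p(r)$ at level $N$. ∎

## 4 Fibres in positive characteristic

We now assume that $\chi$ is the character of an irreducible representation $\rho$. We bound the fibres of $\mathcal L_N$ at all closed points.

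### 4.1 A pants decomposition

The restriction of $\rho$ to $\pi_1\Sigma$ is irreducible, since $\pi_1\Sigma$ surjects onto $\pi_1M$. By a theorem of Detcherry, Le Fils and Santharoubane [DLS], $\Sigma$ therefore has a pants decomposition $\mathcal P$ with two properties. The representation $\rho$ is irreducible on every pair of pants, and no curve of $\mathcal P$ has trace $\pm2$.

We write $\tau_c$ for the Dehn twist along $c$.

**Lemma 4.1.** *For each $c\in\mathcal P$ there is a simple closed curve $y_c$ that meets $c$ once or twice, is disjoint from the other curves of $\mathcal P$, and satisfies $\chi(\tau_cy_c)\neq\chi(y_c)$.*

*Proof.* Cut $\Sigma$ along the other curves of $\mathcal P$, and let $S$ be the component containing $c$. It is a one-holed torus or a four-holed sphere. Choose the base point so that $\rho$ and $\rho\circ\tau_c$ agree on a pair of pants adjacent to $c$.

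Suppose these two representations of $\pi_1S$ have the same character. They are then conjugate. The conjugating matrix centralises an irreducible pants group, so it is $\pm1$ and the representations are equal. For the torus this gives $\rho(c)=1$. For the sphere it shows that $\rho(c)$ centralises the second pants group, so $\rho(c)=\pm1$. Both are excluded.

By the Fricke relations, a character of $S$ is determined by its values on $\partial S$, on $c$, and on two curves meeting $c$ minimally. The twist fixes $\partial S$ and $c$. So it changes the value of $\chi$ on one of these two curves. ∎

We enlarge $\Delta$ so that the following two conditions hold in addition to (3.1).

* **(a)** For every $c\in\mathcal P$, the elements $\chi(c)^2-4$ and $\chi(\tau_cy_c)-\chi(y_c)$ are units of $R$.
* **(b)** Each $\operatorname{Spec}C(H_i)$ is smooth over $\mathbb Z$ along the $R$-point $\chi$.

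Condition (b) can be met because irreducible characters of a free group are smooth points in characteristic zero, and smoothness is an open condition. Neither condition involves $N$.

### 4.2 Representations of the skein algebra

Let $k$ be an algebraically closed field with a homomorphism $R\to k$, and let $q\in k$ have order $N$. We still write $\chi$ for the resulting $k$-valued character.

Diagonalising the curves of a pants decomposition is a standard method over $\mathbb C$; see [DS]. The next argument uses Dehn twists in place of explicit formulas, and it works over $k$.

**Proposition 4.2.** *Let $V$ be a nonzero left or right $\mathrm{Sk}(\Sigma;k)$-module on which $T_N(\gamma)$ acts by $\chi(\gamma)$ for every simple closed curve $\gamma$. Then $\dim V\geq N^{3g-3}$.*

*Proof.* We may assume that $N>1$ and that $V$ is finite-dimensional. Passing to the dual if necessary, we may also assume that $V$ is a left module.

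For $c\in\mathcal P$, write $\chi(c)=u^N+u^{-N}$. By (a), $u^{2N}\neq1$. So $T_N(x)-\chi(c)$ has the $N$ distinct roots $u\omega+u^{-1}\omega^{-1}$, where $\omega^N=1$. The curves of $\mathcal P$ are therefore simultaneously diagonalisable on $V$.

Fix $c$, and let $V'$ be a nonzero joint eigenspace of the other curves. We will show that all $N$ roots occur as eigenvalues of $c$ on $V'$. Changing one coordinate at a time then shows that all $N^{3g-3}$ joint eigenvalues occur in $V$.

**Step 1** (product formulas). Let $y_c$ meet $c$ in $i\in\{1,2\}$ points, and put $a=A^i$. Then $a^2$ is a primitive $N$-th root of unity, and in particular $a^4\neq1$.

For $m\in\mathbb Z$, let $y_m$ be the multicurve obtained from $y_c$ by twisting $m/i$ of a turn along $c$. Thus $y_{m+i}=\tau_c^{\pm1}y_m$, with a fixed sign. Resolving the crossings gives
$$c\,y_m=a\,y_{m+1}+a^{-1}y_{m-1}+r_m,\qquad y_m\,c=a^{-1}y_{m+1}+a\,y_{m-1}+r_m.\tag{4.1}$$
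If $i=1$ then $r_m=0$. If $i=2$ then $r_m$ is a sum of diagrams disjoint from $c$. In both cases $r_m$ commutes with $c$. All these elements preserve $V'$.

Index the possible eigenvalues of $c$ as
$$\lambda_n=ua^{2n}+u^{-1}a^{-2n},\qquad n\in\mathbb Z/N.$$
Let $Y_m$ be the block of $y_m$ from the $\lambda$-eigenspace of $V'$ to the $\lambda'$-eigenspace.

**Step 2** (diagonal blocks). Let $\lambda=\lambda'$. Subtracting the two equations (4.1) gives $Y_{m+1}=Y_{m-1}$.

If $i=1$, we also get $\lambda Y_m=(a+a^{-1})Y_{m+1}$, and hence $\big(\lambda^2-(a+a^{-1})^2\big)Y_m=0$. The scalar is nonzero because $T_N(\lambda)\neq\pm2$, so $Y_m=0$.

For both values of $i$, we conclude that $Y_{m+i}=Y_m$.

**Step 3** (other blocks). Let $\lambda\neq\lambda'$. Then $r_m$ does not contribute, and (4.1) gives $Y_{m+1}=\kappa Y_m$ and $Y_{m-1}=\kappa'Y_m$, where
$$\kappa=\frac{a\lambda'-a^{-1}\lambda}{a^2-a^{-2}},\qquad\kappa'=\frac{a\lambda-a^{-1}\lambda'}{a^2-a^{-2}}.$$
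If the block is nonzero, then $\kappa\kappa'=1$, and therefore
$$\lambda=a^{-1}\kappa+a\kappa^{-1},\qquad\lambda'=a\kappa+a^{-1}\kappa^{-1}.$$
So nonzero blocks join only consecutive eigenvalues. The block from $\lambda_n$ to $\lambda_{n+1}$ has factor $\kappa_n=ua^{2n+1}$. The block in the opposite direction has factor $\kappa_n^{-1}$.

**Step 4** (a missing eigenvalue). Suppose some $\lambda_n$ does not occur on $V'$. The remaining indices then form a path in the cycle $\mathbb Z/N$. Along this path we can choose nonzero scalars $h_n$ with $h_{n+1}=\kappa_n^ih_n$.

Let $h$ act by $h_n$ on the $\lambda_n$-eigenspace. Steps 2 and 3 give $hy_mh^{-1}=y_{m+i}$ on $V'$. The scalar operators $T_N(y_c)$ and $T_N(\tau_cy_c)$ are therefore conjugate, hence equal. So $\chi(y_c)=\chi(\tau_cy_c)$ in $k$, contrary to (a). ∎

**Theorem 4.3.** *For every odd $N$ and every maximal ideal $\mathfrak m$ of $R_N$, the fibre $\mathcal L_N/\mathfrak m\mathcal L_N$ has dimension at most one.*

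*Proof.* The ideal $\mathfrak m$ contains $\Phi_N$ and a prime $p\nmid\Delta$. By Theorem 3.4(3), we may assume that $p\nmid N$. Then $q$ has order exactly $N$ in an algebraic closure $k$ of $R_N/\mathfrak m$.

Let $V_i$ be the fibre of $\mathrm{Sk}(H_i;k)$ at $\chi$. By (b) and Proposition 2.4, it has dimension $N^{3g-3}$. Proposition 4.2 applies to each of its nonzero submodules, so $V_i$ is a simple $\mathrm{Sk}(\Sigma;k)$-module.

Every link in $M$ can be isotoped off $\Sigma$. By (3.2), the space $\mathcal L_N\otimes_{R_N}k$ is therefore a quotient of $V_1\otimes_{\mathrm{Sk}(\Sigma;k)}V_2$. The dual of this tensor product is $\operatorname{Hom}_{\mathrm{Sk}(\Sigma;k)}(V_2,V_1^*)$. It has dimension at most one by Schur's lemma. ∎

## 5 The relation

It remains to show that the modules $\mathcal L_N$ have no torsion. We use the gluing to bring in infinitely many roots of unity at once.

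**Lemma 5.1.** *Let $\chi$ be any rigid character, with $\Delta$ as in (3.1), and let $\mathfrak m$ be a maximal ideal of $R_N$. If $\dim\mathcal L_N/\mathfrak m\mathcal L_N\leq1$, then $\mathcal L_N$ is free of rank one at $\mathfrak m$.*

*Proof.* Let $p$ be the residue characteristic, and let $\mathcal O$ be the completion of $R_N$ at $\mathfrak m$. This is a regular local ring, hence a unique factorisation domain. By Nakayama's lemma, $\mathcal L_N\otimes\mathcal O\simeq\mathcal O/J$ for some ideal $J$.

Let $N'=Np^b$. The ring $R[q]/\Phi_{N'}$ is reduced. Each of its minimal primes comes from a complex embedding of $K$ together with a primitive $N'$-th root of unity. By (3.2) and Theorem 2.3, all these primes lie in the support of $\mathcal L_{N'}/\Phi_{N'}$. So this finitely generated module is faithful, and it remains faithful after completion.

By Theorem 3.4(3), one of its completions is $\mathcal O/(J,\Phi_{N'})$, up to a ring automorphism fixing $q$. Therefore
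$$J\subset\Phi_{Np^b}\,\mathcal O\qquad\text{for all }b\geq0.$$

The elements $\Phi_{Np^b}$ are non-units of $\mathcal O$. They are pairwise coprime, because they are comaximal after inverting the prime element $p$ and none is divisible by $p$. A nonzero element of $\mathcal O$ has only finitely many prime factors. Hence $J=0$. ∎

**Theorem 5.2.** *Let $\chi$ be rigid and irreducible, and let $\Delta$ satisfy (3.1), (a) and (b). Then the modules $\mathcal L_N$ form a Habiro line. The module $\mathcal L(M,\chi)=\Gamma(\mathcal L)$ is invertible over $\mathcal H_R$, and $\mathrm{Sk}(M)[1/\Delta]$ maps to it with dense image.*

*Proof.* Each $\mathcal L_N$ is invertible by Theorem 4.3 and Lemma 5.1. Theorem 3.4 provides the gluing maps. Proposition 2.6 then shows that $\Gamma(\mathcal L)$ is invertible.

The gluing maps are induced by the identity of $\mathrm{Sk}(M)$. So every skein $L$ defines a compatible family $\langle L\rangle=(\langle L\rangle_N)$.

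For density, we must show that $\mathrm{Sk}(M)[1/\Delta]\to\mathcal L[P]$ is onto for every $P$. The target is finitely generated over $\mathbb Z[1/\Delta]$, so it suffices to check this modulo each $p\nmid\Delta$. By (2.3), the target modulo $p$ is a finite product of quotients of $\mathrm{Sk}(M)$. These are supported at pairwise comaximal ideals $(p,\Phi_N)$ with $p\nmid N$. The Chinese remainder theorem gives surjectivity. ∎

By (3.2), $\mathcal L_1/(q-1)=R$, with the empty link corresponding to $1$. So $\langle\varnothing\rangle_1$ is a basis of $\mathcal L_1$. For a framed link $L$, define $W(L)\in R[[q-1]]$ by
$$\langle L\rangle_1=W(L)\,\langle\varnothing\rangle_1.$$
It satisfies the Kauffman relations and has constant term $\chi(L)$.

**Corollary 5.3.** *Let $p\nmid\Delta$ and let $\zeta$ have order $p^b$. There is a unique linear form $W_\zeta\colon\mathrm{Sk}(M;K(\zeta))\to K(\zeta)$, at $q=\zeta$, such that*
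$$W_\zeta(\varnothing)=1,\qquad W_\zeta\big(L\cup T_{p^b}(\gamma)\big)=\chi(\gamma)\,W_\zeta(L).$$
*For every link $L$, the series $W(L)$ converges $p$-adically at $\zeta$, and*
$$W(L)(\zeta)=\varphi_p^b\big(W_\zeta(L)\big)\quad\text{in }K\otimes\mathbb Q_p(\zeta),$$
*where $\varphi_p$ fixes $\zeta$.*

*Proof.* By Theorem 3.4(3), $\langle\varnothing\rangle_{p^b}$ is a basis of $\mathcal L_{p^b,p}$, and in this module
$$\langle L\rangle_{p^b}=\varphi_p^{-b}\big(W(L)\big)\,\langle\varnothing\rangle_{p^b}.\tag{5.1}$$

Since $p$ is unramified in $K$, the ring $R[q]/\Phi_{p^b}$ is a domain with fraction field $K(\zeta)$. So the empty link is nonzero in the one-dimensional space $\mathcal L_{p^b}\otimes K(\zeta)$. By (3.2), this gives the existence and uniqueness of $W_\zeta$. Setting $q=\zeta$ in (5.1) gives the formula. ∎

The Frobenius twist has a visible consequence for the series $W(L)$ itself.

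**Corollary 5.4.** *If $W(L)$ is a rational function of $q$, then $\chi(L)$ lies in an abelian extension of $\mathbb Q$.*

*Proof.* Write $W(L)=u/v$ with $u,v\in R[q]$ and $v(1)\neq0$. Let $p\nmid\Delta$ and let $\zeta$ have order $p$. By Corollary 5.3, the ratio $\langle L\rangle_p/\langle\varnothing\rangle_p$ has a Taylor expansion $w\in K(\zeta)[[q-\zeta]]$. By (5.1),
$$\varphi_p^{-1}(v)\,w=\varphi_p^{-1}(u).$$

Project this identity to the completion of $K'$ at a prime above $p$, with Frobenius element $\sigma$. We find that $w$ is the expansion of $\sigma^{-1}(u/v)\in K'(q)$. So $\sigma^{-1}(u/v)$ is the same for every $\sigma$ in the Frobenius class of $p$.

By Chebotarev's theorem, every conjugacy class of $G$ is such a class. Setting $q=1$, we see that $\sigma(\chi(L))$ depends only on the conjugacy class of $\sigma$. Hence every commutator in $G$ fixes $\chi(L)$. ∎

At prime power orders Section 4 is not needed, so reducible and central characters can be included.

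**Corollary 5.5.** *Suppose the character scheme of $M$ consists of $d$ reduced points. For all but finitely many primes $p$, and every $q\in\mathbb C$ of $p$-power order, $\dim\mathrm{Sk}(M;\mathbb C)=d$.*

*Proof.* Choose $\Delta$ so that (3.1) holds for each Galois orbit of characters, and let $p\nmid\Delta$. For each orbit, $\mathcal L_1$ is cyclic, hence free of rank one by Lemma 5.1. By Theorem 3.4(3), $\mathcal L_{p^b}/\Phi_{p^b}$ is then free of rank one at the primes above $p$. So it has rank one over the domain $R[q]/\Phi_{p^b}$.

The threading action decomposes $\mathrm{Sk}(M;\mathbb C)$ into its fibres at the $d$ characters. By (3.2), each fibre is one-dimensional. ∎

**Remark 5.6.** Three things are not proved here.

First, it is natural to expect that $\mathcal L(M,\chi)$ agrees with the module of [GSWZ] attached to the Bloch class of $\chi$, up to the normalisation of $q$ and a twist of finite order. Our construction does not compute the class of $\mathcal L(M,\chi)$ in the Picard group of $\mathcal H_R$.

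Second, we have not treated roots of unity of even order. For reducible characters we have constructed the action and the gluing, but not proved invertibility at all orders.

Third, completion forgets divisible elements. So Theorem 5.2 does not decide the conjecture of [DKS] that the skein module of a closed manifold without essential surfaces is finitely generated.

## References

[AF] Abdiel N., Frohman C., The localized skein algebra is Frobenius, *Algebr. Geom. Topol.* **17** (2017).

[Bu] Bullock D., Rings of $\mathrm{SL}_2(\mathbb C)$-characters and the Kauffman bracket skein module, *Comment. Math. Helv.* **72** (1997).

[BW] Bonahon F., Wong H., Representations of the Kauffman bracket skein algebra I: invariants and miraculous cancellations, *Invent. Math.* **204** (2016).

[DKS] Detcherry R., Kalfagianni E., Sikora A.S., Kauffman bracket skein modules of small 3-manifolds, *Adv. Math.* **467** (2025), arXiv:2305.16188.

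[DLS] Detcherry R., Le Fils T., Santharoubane R., Compatible pants decompositions for $\mathrm{SL}_2(\mathbb C)$-representations of surface groups, *Groups Geom. Dyn.*

[DS] Detcherry R., Santharoubane R., An embedding of skein algebras of surfaces into localized quantum tori from Dehn–Thurston coordinates, *Geom. Topol.* **29** (2025).

[FFK] Farajzadeh-Tehrani M., Frohman C., Kania-Bartoszyńska J., The Kauffman bracket skein module at an irreducible representation, arXiv:2402.17037.

[FKL] Frohman C., Kania-Bartoszyńska J., Lê T.T.Q., Sliced skein algebras and geometric Kauffman bracket, *Adv. Math.* (2025).

[GJS] Gunningham S., Jordan D., Safronov P., The finiteness conjecture for skein modules, *Invent. Math.* **232** (2023), arXiv:1908.05233.

[GL] Garoufalidis S., Lê T.T.Q., From 3-dimensional skein theory to functions near $\mathbb Q$, preprint, 2023.

[GSWZ] Garoufalidis S., Scholze P., Wheeler C., Zagier D., The Habiro ring of a number field, arXiv:2412.04241.

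[GW] Garoufalidis S., Wheeler C., A lift of the colored Jones polynomial of a knot, arXiv:2603.01619.

[Hab] Habiro K., A unified Witten–Reshetikhin–Turaev invariant for integral homology spheres, *Invent. Math.* **171** (2008).

[Hai] Haïoun B., Relating stated skein algebras and internal skein algebras, *SIGMA* **18** (2022), 042, arXiv:2104.13848.

[Ho] Hochster M., Rings of invariants of tori, Cohen–Macaulay rings generated by monomials, and polytopes, *Ann. of Math.* **96** (1972).

[Ki] Kinnear P., Non-semisimple Crane–Yetter theory varying over the character stack, preprint, 2024.

[Le] Lê T.T.Q., On Kauffman bracket skein modules at roots of unity, *Algebr. Geom. Topol.* **15** (2015).

[PS] Przytycki J.H., Sikora A.S., On skein algebras and $\mathrm{Sl}_2(\mathbb C)$-character varieties, *Topology* **39** (2000).

[Wag] Wagner F., $q$-Hodge complexes over the Habiro ring, preprint, 2025.

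[Wal] Walker K., TQFTs, notes, 2006.
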